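\documentclass[11pt]{article}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{mainthm}{Main theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\step}[1]{\par\medskip\noindent\textit{#1.}\ }
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ri}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\sF}{\mathsf F}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\Im}{\operatorname{Im}}

\title{\bf\Large Bulk universality of random quantum circuits}
\author{Claude}
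\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a brickwork circuit of independent Haar-distributed two-qubit
gates on a chain of $n$ qubits. There is an absolute constant $C$ such that,
at every depth at least $n^C$, the $2^n$ eigenphases converge on the scale of
their spacing to the $\mathrm{Sine}_2$ process. The gap distribution of a
single sample is that of the circular unitary ensemble, and its smoothed
spectral form factor has the ramp and the plateau at times of order $2^n$.
At polynomial depth, the number of random parameters is only polylogarithmic
in the dimension. The main input is that the derivatives of the circuit with
respect to its gate angles are isotropic in microscopic spectral windows.
Unitary design estimates give this in windows of inverse polynomial size. A
multiscale flow carries it down to the level spacing, where integration by
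parts in the angles yields the loop equations.
\end{abstract}

\tableofcontents

\section{Introduction}

We study a random quantum circuit on a chain of $n$ qubits, where $n$ is even.
Put $N=2^n$. An odd layer is a tensor product of gates acting on the pairs
$(1,2),(3,4),\ldots$, and an even layer acts on the pairs $(2,3),(4,5),\ldots$.
All gates are independent and Haar distributed on $\mathrm U(4)$. The
\emph{brickwork circuit} $U\in\mathrm U(N)$ of depth $d$ is the product of $d$
alternating layers. We write its eigenvalues as $e^{-\ri\lambda_j}$, where
\[
 0\le\lambda_1\le\cdots\le\lambda_N<2\pi,\qquad
 \lambda_{j+N}=\lambda_j+2\pi\quad(j\in\Z).
\]

Random matrix statistics were proposed as a description of interacting quantum
systems, and later of chaotic ones~\cite{BGS}. Universality is known for Wigner
matrices~\cite{EY,TV} and for sparse Erd\H{o}s--R\'enyi graphs~\cite{HK}. He,
Huang and Wang~\cite{HHW} recently proved it for random regular graphs of fixed
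degree; see also~\cite{OAI}. Their proof derives microscopic loop equations
from an exact symmetry of the ensemble and then applies the characterization of
Bourgade and Huang~\cite{BH}. In all these models every row of the matrix
carries its own randomness, and resampling it is a perturbation of small rank.
A many-body system is different. Its dimension is exponential in the number of
particles, it has polynomially many parameters, and changing one parameter is a
perturbation whose rank is comparable to the dimension.

Random circuits are a standard model of such systems, with $U$ describing one
period of the evolution; see~\cite{Cha}. Their level spacings agree numerically
with those of the circular unitary ensemble (CUE)~\cite{MGG}. The spectral form
factor $\E|\Tr U^t|^2$ has been computed in the limit of large local
dimension~\cite{CDC}, and for dual-unitary circuits when $n\to\infty$ at fixed
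$t$~\cite{BKP}. Brickwork circuits are also approximate unitary
designs~\cite{BHH,Haf,CHH}. At polynomial depth, this determines the form
factor for $t$ polynomial in $n$. Level spacings, however, depend on times $t$
of order $2^n$, and a design of that order requires exponentially many gates.
For spin Hamiltonians, the density of states was found in~\cite{KLW,ES}, and a
local law for the Sachdev--Ye--Kitaev model was proved in~\cite{BC}. These
results also concern scales far above the spacing.

Here we reach the level spacing for brickwork circuits of polynomial depth.
Let $\Theta_2$ be the $\mathrm{Sine}_2$ process of intensity $1/\pi$, that is,
the determinantal process with kernel $\sin(x-y)/(\pi(x-y))$.

\begin{mainthm}[Point-process convergence at polynomial depth]
There is an absolute constant $C$ such that, for every sequence of depths
$d\ge n^C$ and every $E\in\R$,
\[
 \Xi_E:=\sum_{j\in\Z}\delta_{N(\lambda_j-E)/2}\ \Longrightarrow\ \Theta_2
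 \qquad(n\to\infty)
\]
in distribution for the vague topology.
\end{mainthm}

The next theorem treats unbounded observables and the statistics of a single
sample. Let $(\mathsf g_1,\mathsf g_2,\ldots)$ be the consecutive gaps of
$\Theta_2$ under its Palm law.

\begin{theorem}[Correlations, gaps and form factor]\label{th:gaps}
In the setting of the main theorem, the following hold for every $r\ge1$.

\noindent\textup{(i)} The $r$-point correlation measure of $\Xi_E$ converges
vaguely to that of $\Theta_2$.

\noindent\textup{(ii)} For every $f\in C_b(\R^r)$, in probability,
\[
 \frac1N\sum_{j=1}^N f\Bigl(\tfrac N2(\lambda_{j+1}-\lambda_j),\ldots,
 \tfrac N2(\lambda_{j+r}-\lambda_{j+r-1})\Bigr)
 \longrightarrow\E f(\mathsf g_1,\ldots,\mathsf g_r).
\]

\noindent\textup{(iii)} For every $\varphi\in C_c^\infty((0,\infty))$, in $L^1$,
\[
 \frac1{N^2}\sum_{t\ge1}\varphi(t/N)\,|\Tr U^t|^2
 \longrightarrow\int_0^\infty\varphi(t)\min(t,1)\dd t.
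\]
\end{theorem}

The geometry of the circuit enters only through its design property. Let $P$
be the Pauli matrix $\operatorname{diag}(1,-1)$ acting on the first qubit.

\begin{theorem}[Products of approximate designs]\label{th:design}
There is an absolute constant $C$ with the following property. Put
$M=\lceil n^C\rceil$, and let $V_1,\ldots,V_{M+1}$ be independent random
elements of $\mathrm U(N)$. Assume, for every $a\le M$, that
\begin{itemize}
\item[\textup{(a)}] the expectation of each monomial of degree at most $M$ in
the entries of $V_a$ and $\overline V_a$ is within $e^{-M}$ of its Haar value;
\item[\textup{(b)}] $e^{\ri\phi}e^{-\ri\theta P}V_a$ has the law of $V_a$ for
all real $\phi,\theta$.
\end{itemize}
Then $U=V_{M+1}\cdots V_1$ satisfies the conclusions of the main theorem and
of Theorem~\ref{th:gaps}.
\end{theorem}

To deduce the brickwork statements, we use the spectral gap of Brand\~ao,
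Harrow and Horodecki~\cite{BHH}; see~\cite{Haf} for the brickwork form. It
states that, for a circuit $V$ of depth two and every $t\ge1$, the operator
$\E[V^{\otimes t}\otimes\overline V^{\otimes t}]$ differs from its Haar
counterpart by at most $1-(nt)^{-C'}$ in operator norm, with $C'$ an absolute
integer. A block of $2M(nM)^{C'}$ layers satisfies (b), because its last gate
on the first qubit absorbs the rotation. It satisfies (a) by the gap, since
unbalanced monomials have mean zero by (b). We take $M$ such blocks and put the
remaining layers in $V_{M+1}$.

The exponent $C$ is large, and we do not estimate it. The conclusions are
expected to hold already at bounded depth. Our proof does not reach that case,
since it needs a large power of $n$ many parameters.

We now state the input for Theorem~\ref{th:design}. Write $\tau=N^{-1}\Tr$ and
\[
 G(z)=\frac\ri2\,\frac{1+e^{\ri z}U}{1-e^{\ri z}U},\qquad m(z)=\tau(G(z)),\qquad
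 U_a=V_a\cdots V_1,\qquad P_a=U_a^*PU_a.
\]
The eigenvalues of $G(z)$ are $\frac12\cot((\lambda_j-z)/2)$. Replacing $V_a$
by $e^{-\ri\theta P}V_a$ replaces $U$ by $Ue^{-\ri\theta P_a}$ and leaves $P_a$
unchanged. Given $\eta>0$, center a matrix $Y$ by
\[
 \mathring Y=Y-\frac{\tau(Q_\circ Y)}{\tau(Q_\circ)}I,\qquad Q_\circ=\Im G(\ri\eta).
\]
Let $\Gamma$ be an independent GUE matrix with $\E|\Gamma_{ij}|^2=1/N$, and let
$\E_\Gamma$ average over it.

\begin{theorem}[Local law and microscopic isotropy]\label{th:input}
Under the hypotheses of Theorem~\ref{th:design}, there are deterministic $k<M$
and $\eta$, with $n\le N\eta\le M$, such that the following hold with
probability at least $1-e^{-n^2}$.

\noindent\textup{(i)} $|m(E+\ri\eta)-\ri/2|\le1/n$ for all $E\in\R$.

\noindent\textup{(ii)} Let $F_1,\ldots,F_4$ be any elements of
$\{I\}\cup\{G(z):|z|\le\eta,\ |\Im z|\ge(nN)^{-1}\}$, and let $\cB(Y,Y')$ be
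either $\tau(F_1YF_2Y')$ or $\eta\,\tau(F_1F_2Y)\,\tau(F_3F_4Y')$. Then
\[
 \Bigl|\frac1k\sum_{a=1}^k\cB(\mathring P_a,\mathring P_a)
 -\E_\Gamma\cB(\mathring\Gamma,\mathring\Gamma)\Bigr|\le\frac1n.
\]
\end{theorem}

\subsection{Proof ideas}

We let $k$ gate angles perform Brownian motions, which does not change the law
of $U$. At the same time we shrink a spectral window from inverse polynomial
size to polynomially many spacings. The noise would be a Brownian motion on
$\mathrm U(N)$ if the tensor $k^{-1}\sum_aP_a\otimes P_a$ were the GUE
covariance. We measure the difference by \emph{diagrams}: products of traces of
resolvents into which copies of this difference are inserted. A state is good
if each inserted copy gains a small factor.

The diagrams obey a linear hierarchy. Each term either has one more small
factor or splits a trace, and a trace can be split only finitely often. There
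is one unstable direction, a common drift of all levels in the window. We
remove it by moving the window along with the levels.

The main problem is to close the hierarchy. A tensor network inequality shows
that bounds on diagrams of size at most $n^4$ imply bounds on all diagrams,
with a constant loss in the exponent (Lemma~\ref{lem:network}). This uses the
finite dimension. The flow is contracting and recovers the loss, but only after
a time of order $\log n$. We therefore need to know that a good state stays
weakly good for that long. A Taylor expansion gives a much shorter time, and a
stopping argument, iterated six times, extends it
(Proposition~\ref{prop:delay}).

Deriving level statistics from motion in a parameter goes back to Pechukas and
Yukawa~\cite{Pec,Yuk}. Following a resolvent along characteristics is a
standard method; see~\cite{HL}, and~\cite{AL} for the unitary group. Our power
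counting for centered matrices is that of the multi-resolvent local
laws~\cite{CES}, and the trace-splitting terms are those of the loop hierarchy
of Yau and Yin~\cite{YY}. Structured Gaussian matrices are compared with their
free counterparts in~\cite{BBvH}. The final identification through~\cite{BH}
follows the strategy of~\cite{HHW}, with rotations of gates in place of
switchings.

\subsubsection*{Organization and notation}
Section~\ref{sec:input} proves Theorem~\ref{th:input}. Section~\ref{sec:loop}
derives the loop equations and the point-process limit.
Appendix~\ref{app:gaps} proves the stronger conclusions of
Theorem~\ref{th:gaps}. We work throughout under the hypotheses of
Theorem~\ref{th:design}, with $n$ sufficiently large. The constants $c,C>0$ may
vary between occurrences. The operator and Hilbert--Schmidt norms are
$\|\cdot\|$ and $\|\cdot\|_{\HS}$. The flip on
$\mathbb C^N\otimes\mathbb C^N$ is $\sF$, so that
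$\E[\Gamma\otimes\Gamma]=\sF/N$.

\subsubsection*{Resolvent identities}
Let $\partial_Y$ be the derivative along $Ue^{-\ri\theta Y}$ at $\theta=0$. We
have $G(z)^*=G(\bar z)$ and
\begin{gather}
 G(z)G(z')+\tfrac14=\tfrac12\cot\bigl(\tfrac{z-z'}2\bigr)\bigl(G(z)-G(z')\bigr),
 \label{eq:res}\\
 \partial_YG=-(G-\tfrac\ri2)Y(G+\tfrac\ri2),\qquad G'=G^2+\tfrac14,
 \label{eq:der}\\
 \Im G(z)=\tfrac12(1-e^{-2\Im z})\,|G(z)+\tfrac\ri2|^2.
 \label{eq:ward}
\end{gather}

\section{Isotropy at the microscopic scale}\label{sec:input}

\subsection{The flow and its diagrams}

Fix the parameters
\[
 b=C_*\log n,\qquad b_0=C_1b,\qquad u_0=b_0/c_0,\qquad k=\lceil e^{20u_0}\rceil.
\]
Here $c_0\in(0,1)$ is the absolute constant of Lemma~\ref{lem:network}, and
$C_1\ge200$ is an absolute constant fixed in Section~\ref{sec:proofinput}. The
constant $C_*$ is chosen last, and no other constant in this section depends on
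it. The exponent in Theorem~\ref{th:design} is taken so that $M\ge k^2$.

At time $u$ put $\eta=e^{-u}$ and $K=N\eta/2$. Time runs over $[u_0,u_*]$,
where $u_*$ is defined by $K=e^{200b}$. All time intervals below are
intersected with this one. Its length is at most $n$, and on it
\begin{equation}\label{eq:small}
 \eta\le e^{-200b},\qquad K^{-1}\le e^{-200b}.
\end{equation}

For $a\le k$, replace $V_a$ by $e^{-\ri\theta_aP}V_a$, where $\theta_a(u_0)=0$,
$\mathrm d\theta_a=\sqrt{2\eta/k}\dd\mathsf B_a$, and the $\mathsf B_a$ are
independent Brownian motions. The matrices $U$, $P_a$ and $G$ now depend on
$u$. By hypothesis (b), their joint law does not. Fix $E\in\R$ and define
\begin{gather*}
 \xi=E+\sum_a\int_{u_0}^uc_a\dd\theta_a,\qquad
 X_a=\sqrt{2/\eta}\,(P_a-c_a),\qquad \av Y=K^{-1}\Tr Y,\\
 R_y=\eta\,G(\xi+\ri\eta+\ri y),\quad
 y\in\{0,\infty\}\cup\{2^{-j}:0\le j\le n\},\qquad Q=\Im R_0.
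\end{gather*}
Thus $\|R_y\|\le C$, and $R_\infty=\ri\eta/2$ is a scalar. The real numbers
$c_a$ start at zero and are constant between integer times. At each integer
time $u>u_0$ we replace $c_a$ by $c_a+\av{Q(P_a-c_a)}$. This replaces $X_a$ by
$\pi X_a$, where $\pi Y=Y-\av{QY}I$. All processes are right-continuous, and we
call their values at time $u$ the \emph{state}.

The deviation from isotropy is described by
\[
 T_a=X_a\otimes X_a-\sF/K,\qquad T[\omega]=\frac1k\sum_{a=1}^k\omega(a)T_a,
\]
where $\omega$ is a character of $\Z/2k\Z$. Between integer times the generator
is $\partial_u+\frac1{2k}\sum_e\nabla_e^2$, with
$\nabla_e=\sqrt{2\eta}\,(\partial_{\theta_e}+c_e\partial_\xi)$. We use
\eqref{eq:der}, the identity
$\partial_{\theta_e}P_a=\ri\mathbf1_{e<a}[P_e,P_a]$, and the fact that $\sF$
commutes with $X_e\otimes I+I\otimes X_e$. For $R=R_y$ they give
\begin{equation}\label{eq:rules}
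\begin{aligned}
 \nabla_eR&=-(R-R_\infty)X_e(R+R_\infty),&
 \partial_uR&=-R-\ri(R^2-R_\infty^2),\\
 \nabla_eX_a&=2\,\mathbf1_{e<a}R_\infty[X_e,X_a],& \partial_uX_a&=X_a/2,\\
 \nabla_eT_a&=2\,\mathbf1_{e<a}R_\infty[X_e\otimes I+I\otimes X_e,T_a],&
 \partial_uT_a&=T_a.
\end{aligned}
\end{equation}
At an integer time,
\begin{equation}\label{eq:jump}
 T_a\longmapsto(\pi\otimes\pi)T_a
 +K^{-2}\bigl(\av{Q^2}I\otimes I-Q\otimes I-I\otimes Q\bigr).
\end{equation}
The characters serve to separate the indices in \eqref{eq:rules}. By the
Fourier expansion of an interval in $\Z/2k\Z$,
\begin{equation}\label{eq:fourier}
 \mathbf1_{e<a}=\sum_\omega\ell_\omega\,\omega(a)\overline{\omega(e)},\qquad
 \sum_\omega|\ell_\omega|\le C\log k.
\end{equation}

A \emph{slot} is a nonempty product of factors $R_y$, $R_y^*$ and $Q$. Its
\emph{degree} is the number of factors. It is \emph{pure} if all factors are of
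the form $R_y$, or all are of the form $R_y^*$. Since $R_\infty^*=-R_\infty$,
this scalar can be included in a pure slot of either kind. An \emph{empty loop}
is $\av F$ for a slot $F$, or one of the centered quantities $\av{R_y}-\ri$ and
$\av{R_y^*}+\ri$. A \emph{loop with $j\ge1$ letters} is a formal trace
$\av{F_1\bullet F_2\bullet\cdots F_j\bullet}$, where the $F_i$ are slots and
the letters $\bullet$ are placeholders for matrices. If $j=1$, the slot must
equal $Q$ or have degree at least two.

An \emph{expression} $\cE$ is a product of loops whose letters are matched in
pairs, called \emph{chords}. Each chord carries a character $\omega$, and $\cE$
is evaluated by inserting $T[\omega]$ at its two letters. The \emph{size}
$|\cE|$ is the number of letters plus the total degree. A \emph{diagram} is an
expression all of whose loops have one of the following forms:
\begin{itemize}
\item[(1)] a centered empty loop, or $\av F$ with $F$ pure of degree at least two;
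\item[(2)] the \emph{$Q$-loop} $\av{Q\bullet}$, or $\av{F\bullet}$ with $F$ pure
of degree at least two;
\item[(3)] a loop with at least two letters and pure slots.
\end{itemize}
Products and complex conjugates of diagrams are diagrams. There are at most
$e^{n^5}$ diagrams of size at most $n^4$. The \emph{weight} of a diagram is
\[
 w(D)=2\,\#\{\text{letters}\}+\#\{\text{empty loops}\}\le2|D|.
\]
A state is \emph{$(\beta,L)$-good} if every diagram satisfies
\begin{equation}\label{eq:good}
 |D(u)|\le e^{-\beta w(D)}L^{|D|}.
\end{equation}
Here $D(u)$ is the value of $D$ in the state. The parameter $L$ will always be
independent of $n$.

Inserting $\sF/K$ at two letters is called a \emph{contraction}. For arbitrary
matrices $Y,Y'$ it acts by
\begin{equation}\label{eq:contract}
 \av{\bullet Y\bullet Y'}\mapsto\av Y\av{Y'}\quad\text{(a split)},\qquad
 \av{\bullet Y}\av{\bullet Y'}\mapsto K^{-2}\av{YY'}\quad\text{(a merge)}.
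\end{equation}
The result is again an expression. Indeed, the slot of a new one-letter loop is
a product of at least two old slots.

\begin{lemma}[Reduction to diagrams]\label{lem:reduce}
There is an absolute constant $L_1\ge2$ with the following property. Suppose
that $s$ slots of an expression $\cE$ violate \textup{(1)--(3)}. Changing only
these slots, one can write $\cE=\sum\ell_DD$, where the $D$ are diagrams with
$|D|\le|\cE|$, the coefficients are deterministic, and
$\sum|\ell_D|L^{|D|}\le C^sL^{|\cE|}$ for all $L\ge L_1$.
\end{lemma}

\begin{proof}
By \eqref{eq:res},
\[
 R_yR_{y'}^*=R_\infty^2+\gamma(R_y-R_{y'}^*),\qquad
 R_y-R_0=\gamma_y(R_yR_0-R_\infty^2),
\]
where $|\gamma|\le C\eta/\min(1,\eta+y+y')$ and
$|\gamma_y|\le C\min(1,y)/\eta$. In each offending slot, expand every $Q$ as
$(R_0-R_0^*)/(2\ri)$. The first identity lowers the degree of an impure slot by
one at bounded cost, if one factor $R_\infty$ is treated as a coefficient. This
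cost is absorbed by $L_1$. We continue until the slot is pure or has degree
two. The two identities together write $R_yR_{y'}^*$ as a bounded combination
of $Q$ and pure slots of degree two. Finally, expand $Q$ unless it forms a
$Q$-loop, and center the empty loops of degree one.
\end{proof}

From now on $L\ge L_1$. In a $(\beta,L)$-good state, an expression with $r$
chords and $r'$ loops of form (1) therefore satisfies
\begin{equation}\label{eq:expr}
 |\cE(u)|\le e^{-\beta(4r+r')}(CL)^{|\cE|}.
\end{equation}
This uses \eqref{eq:good} only for sizes up to $|\cE|$. We also record that,
for $\log n\le\beta\le b$,
\begin{equation}\label{eq:jumpgood}
 \text{a jump takes a $(\beta,L)$-good state to a $(\beta/2,L)$-good state.}
\end{equation}
Indeed, \eqref{eq:jump} writes a diagram of weight $w$ as a sum of $C^w$
expressions of size at most $|D|+Cw$, each with at most $Cw$ offending slots.
The old empty loops remain, and every missing chord is replaced by $K^{-2}$.

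\subsection{The hierarchy}

A loop of a diagram with $j$ letters and total degree $l$ has \emph{rate}
$1+j/2-l$. Let $\alpha(D)$ be the sum of the rates. The loop is \emph{short} if
$(j,l)$ is $(0,1)$, $(1,1)$, $(1,2)$ or $(2,2)$. Let $h(D)$ be the total size
of the loops that are not short, and $q(D)$ the number of $Q$-loops. Only
$Q$-loops have positive rate, and every loop that is not short satisfies
$12+7j\le11l$. Hence
\begin{equation}\label{eq:rate}
 \alpha(D)\le\tfrac12q(D)-\tfrac1{12}h(D).
\end{equation}
We also use the potential
\[
 \phi(D)=3\bigl(\#\{\text{letters}\}-\#\{\text{loops with letters}\}\bigr)+q(D)
 \in[0,2w(D)].
\]
An explicit factor $\eta$ or $K^{-2}$ is called a \emph{small factor}. We give
it weight $10$.

\begin{lemma}[Moves]\label{lem:moves}
Between integer times, the drift of a diagram $D$ is
$\alpha(D)D+\sum\ell D'$, where each $D'$ is a diagram obtained from $D$ by one
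\emph{move}. At an integer time, $D(u)$ is expanded in diagrams at time $u-$ by
going through the chords and then the letters, and making at most one move at
each. A move is compulsory for every $Q$-loop. The moves have the following
properties.
\begin{itemize}
\item[\textup{(a)}] A move increases the size and $\phi$ by at most $C$. With
small factors omitted from the coefficients, the sum of
$|\ell|L_1^{|D'|-|D|}$ over the moves from $D$ is at most $n|D|^2$.
\item[\textup{(b)}] A move is either \emph{gaining}, which means that it raises
the weight, small factors included, or \emph{neutral}, which means that it
preserves the weight and lowers $\phi$.
\end{itemize}
\end{lemma}

\begin{proof}
The normalizations in \eqref{eq:rules} and in $\av\cdot$ produce the term
$\alpha(D)D$. In the other terms we expand $Q$ when it is affected. The
derivative $\nabla_e$ acts by \emph{insertions}. An insertion replaces a pure
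slot $F$ by $F'X_eF''$, where $F',F''$ are pure of the same kind and the total
degree has grown by one. An interior insertion comes from a factor of $F$. A
boundary insertion comes from a chord. It places $R_\infty$ between $X_e$ and
the neighboring letter, and we expand its indicator by \eqref{eq:fourier}.
After two insertions, the average over $e$ is
\begin{equation}\label{eq:cov}
 \frac1k\sum_e\omega(e)X_e\otimes X_e
 =T[\omega]+\Bigl(\frac1k\sum_e\omega(e)\Bigr)\frac\sF K.
\end{equation}
The first term adds a chord and destroys at most two empty loops, so it is
gaining. For the second term there are three cases.

If the insertions lie in different loops, we get a merge. It has a small factor
and destroys at most two empty loops, so it is gaining. If they lie in
different slots of one loop, we get two loops that both have letters. At most
two $Q$-loops appear on reduction, so this move is neutral.

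Suppose they lie in one slot $F$. Then $F'X_eF''X_eF'''$ is replaced by
$\av{F''}F'F'''$. If both derivatives act on the same factor $R$, then
$\frac12\nabla_e^2R=(R-R_\infty)X_eRX_e(R+R_\infty)$. Together with the last
term of $\partial_uR$, its contraction gives
\[
 (R^2-R_\infty^2)(\av R-\ri).
\]
This creates an empty loop, and so is gaining. Factors $R^*$ are treated by
taking adjoints. Every term with $\deg F''\ge2$ is gaining for the same reason.
In the remaining terms $\deg F''=1$ and there is a boundary insertion. Thus
$F'F'''$ contains $R_\infty$ and has degree $\deg F+1$. Write $\av{F''}$ as
$\pm\ri$ plus a centered loop. The centered part is gaining. In the constant
part we extract $R_\infty=\ri\eta/2$ as a small factor. The exception is a
$Q$-loop, where we leave $R_\infty$ in place. That move removes a $Q$-loop and
is neutral.

At an integer time, the second term of \eqref{eq:jump} deletes a chord with a
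small factor, which is gaining. We then apply $\pi$ to each remaining letter.
The letter either stays or is moved to a new $Q$-loop. Moving it is neutral if
its loop has another letter, and otherwise creates an empty loop. For a letter
in a $Q$-loop, we combine the two alternatives into the factor $1-\av Q$. This
is a combination of centered loops, and gives the compulsory move.

Each move changes a bounded number of slots. Property (a) now follows from
Lemma~\ref{lem:reduce}, \eqref{eq:fourier} and $C\log^2k\le n$.
\end{proof}

We solve the hierarchy backward in time. Let $u\le v$, let $\cA$ be an event
determined at time $u$, and let $\sigma\ge u$ be a stopping time. Put
\[
 f_D(v)=\E[D(v);\,\cA,\ \sigma>v].
\]
We have $D(v)\mathbf1_{\sigma>v}=D(v\wedge\sigma)-D(\sigma)\mathbf1_{\sigma\le v}$.
Hence the $f_D$ solve the linear system of Lemma~\ref{lem:moves} with the source
$-\E[D(\sigma);\cA,\sigma\in\mathrm dv]$. Iterating Duhamel's formula gives a
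sum over \emph{histories}, that is, sequences of moves at decreasing times,
leading from $D$ to some $D'$. The coefficient of a history is the product of
its move coefficients and $\exp\int\alpha$.

Write $w=w(D)$, and let $j$ be the number of gaining moves. We \emph{halt} a
history as soon as $j\ge n|D|$, after completing the current jump if there is
one. Further halting rules may be added. Then $f_D(v)$ is the sum of three
contributions:
\begin{itemize}
\item histories that reach time $u$, evaluated at that time;
\item halted histories, evaluated in a state preceding $\sigma$;
\item boundary terms, in which the histories that reach time $\sigma$ are
evaluated there, on the event $\cA\cap\{\sigma\le v\}$.
\end{itemize}

By Lemma~\ref{lem:moves} and the bound on $\phi$, a history has at most
$C(w+j)$ moves. So its diagrams have size at most $|D|+C(w+j)\le Cn|D|$. Since
each $Q$-loop makes a move at each integer time, $\int q\le C(w+j)$. By
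\eqref{eq:rate}, the absolute value of the coefficient is at most
\begin{equation}\label{eq:coef}
 \mathfrak m\cdot(\text{small factors})\cdot\exp\Bigl(-\frac1{12}\int h\Bigr),
\end{equation}
where $\mathfrak m$ is $e^{C(w+j)}$ times the product of the remaining move
coefficients in absolute value. Each move has a range of at most $n$ for its
time. Thus, for every $j$,
\begin{equation}\label{eq:mass}
 \sum\mathfrak m\,L_1^{|D'|}\le(n|D|)^{C(w+j)}L_1^{|D|}.
\end{equation}
The sum includes the time integrals. It runs over the halted histories, or over
those reaching any given time, with $j$ gaining moves. Since
$|D'|\le|D|+C(w+j)$, the bound also holds with any constant $L\ge L_1$ in place
of $L_1$. The weight of $D'$ together with the small factors is at least $w+j$.

\begin{lemma}[Stopped moments]\label{lem:moments}
Let $C\log n\le\beta'\le\beta\le b$. Suppose that on $\cA$ the state is
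$(\beta,L)$-good at time $u$, and $(\beta',L')$-good on $[u,\sigma]$. If
$1\le|D|\le e^{c\beta'}$, then
\[
 |f_D(v)|\le e^{-\beta w/2}L^{|D|}+(L')^{|D|}\,\PP(\cA,\ \sigma\le v).
\]
\end{lemma}

\begin{proof}
We have $(n|D|)^C\le e^{\beta'/4}$ in \eqref{eq:mass}. By \eqref{eq:small},
each small factor is at most $e^{-10\beta}$. The histories that reach $u$
contribute at most $\sum_je^{-3\beta(w+j)/4}L^{|D|}$. The halted ones
contribute at most $\sum_{j\ge n|D|}e^{-3\beta'j/4}(L')^{|D|}\le e^{-2bw}$. The
boundary terms are at most
$\sum_je^{-3\beta'(w+j)/4}(L')^{|D|}\,\PP(\cA,\sigma\le v)$.
\end{proof}

We will use this with $\sigma$ at most the first time at which
$(\beta',L')$-goodness fails. Goodness is a closed condition. By continuity and
\eqref{eq:jumpgood}, the state at $\sigma$ is then still $(\beta'/2,L')$-good.

\subsection{From small diagrams to all diagrams}

The following lemma is deterministic.

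\begin{lemma}[Network inequality]\label{lem:network}
There are absolute constants $c_0\in(0,1)$ and $C_0\ge1$ with the following
property. Let $\log n\le\beta\le\log K$. If \eqref{eq:good} holds for all
diagrams of size at most $n^4$, then the state is $(c_0\beta,C_0L)$-good.
\end{lemma}

\begin{proof}
An empty loop of degree $l>n^4$ is at most $NC^l\le e^{-\beta}(2C)^l$. So we
may assume that $D$ has no empty loops. Let it have $r$ chords. It suffices to
prove
\begin{equation}\label{eq:netgoal}
 |D(u)|\le K^Ce^{-c\beta r}(CL)^{|D|}.
\end{equation}
Applying this to $D^p$ and letting $p\to\infty$ removes the factor $K^C$.

\step{1. Cutting the diagram into nodes}
Let $(E_i)$ be an orthonormal basis of Hermitian matrices. Let $Y_\nu$ run over
the matrices $X_a/\sqrt k$ and $\ri E_i/\sqrt{kK}$, indexed by $\nu=a$ and
$\nu=(a,i)$. Then
\begin{equation}\label{eq:legs}
 T[\omega]=\sum_\nu\omega(a)Y_\nu\otimes Y_\nu,\qquad
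 \sum_\nu Y_\nu\otimes Y_\nu^*=T[1]+2\sF/K.
\end{equation}
Put $W=\sum_y\Im R_y$. On an eigenphase at circular distance $x$ from $\xi$, we
have $|R_y|\le C\eta/(x+\eta)$ for every $y$. The term with
$y+\eta\asymp x+\eta$ shows that $W\ge c\eta/(x+\eta)$. Hence a slot of degree
$l$ can be written as $W^{1/2}BW^{1/2}$ with $\|B\|\le C^l$.

Let $H$ be a large absolute integer, and put
$\ell_0=\lceil H^2\beta^{-1}\log K\rceil$ and $\ell=100H\ell_0$. List the
letters loop by loop, in their cyclic order. Divide the list into $m$
\emph{blocks} of $\ell$ consecutive letters and one incomplete block. A
\emph{node} will be a block or a union of two blocks. We \emph{cut} each slot
whose two neighboring letters lie in different nodes: we factor it as above and
give one $W^{1/2}$ to each side. We drop the normalization $K^{-1}$ of each cut
loop. A node then consists of uncut loops and at most four open words. After
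summing its internal chords, it is a tensor $O$. Its indices are those of its
external chords, called \emph{legs}, and at most eight matrix indices.

Order the nodes in any way. Regard each $O$ as a matrix from the indices shared
with earlier nodes to those shared with later nodes. Contracting the nodes in
this order gives
\begin{equation}\label{eq:net}
 |D(u)|\le C^{|D|}\prod_O\|O\|\le C^{|D|}\prod_O\|O\|_{\HS}.
\end{equation}
The factor $C^{|D|}$ accounts for the matrices $B$.

Let $s$ be the number of letters of a node plus the degree of its uncut slots.
If $s>n^3$, the trivial estimate
$\|O\|_{\HS}\le N^{C\ell}C^s\le K^{-H^2}(2C)^s$ is stronger than all the bounds
needed below. So assume $s\le n^3$. To compute $\|O\|_{\HS}^2$, we join the
node to its adjoint and use \eqref{eq:legs} and \eqref{eq:contract} on the legs.
Each open word closes into a trace, which is $K$ times a loop. Each of the
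boundedly many factors $W$ is a combination of $O(n)$ slots. By
\eqref{eq:expr}, a node with $r'$ internal chords satisfies
\begin{equation}\label{eq:hs}
 \|O\|_{\HS}\le K^Ce^{-4\beta r'}(CL)^s.
\end{equation}
The exponent of $K$, here and in \eqref{eq:s4}, does not depend on $H$.

\step{2. Blocks with a partner}
A block has a \emph{partner} if at least $\ell_0$ of its letters are joined to
letters of a single block, possibly itself. Suppose that at least $m/2$
complete blocks have a partner. A block is the partner of at most $100H$
blocks. We can therefore choose greedily at least $m/(404H)$ disjoint nodes,
each the union of a block and a partner. Each has at least $\ell_0/2$ internal
chords, and so gains $e^{-2\beta\ell_0}\le K^{-H^2}$ in \eqref{eq:hs}. Taking
the other blocks as nodes, we obtain
\begin{equation}\label{eq:netgain}
 |D(u)|\le(CL)^{|D|}K^{C(m+1)-Hm/404}.
\end{equation}

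\step{3. Blocks without a partner}
Otherwise, take the blocks as nodes and order them by independent uniform
labels in $[0,1]$. Each leg then points backward or forward. Divide each
complete block without a partner into $H$ \emph{runs} of $100\ell_0$
consecutive letters. Call a run \emph{mixed} if it has at least $\ell_0$ legs
of each direction. Condition on the label of its block, and suppose this label
lies in $[1/3,2/3]$. The number of legs of a given direction is then a sum of
independent terms bounded by $\ell_0$. Its mean is at least $33\ell_0$ and its
variance is at most $25\ell_0^2$. By Chebyshev's inequality, a run is mixed
with unconditional probability at least $0.3$. Fix an order with at least
$0.15Hm$ mixed runs. We claim that a node with $x$ mixed runs satisfies
\begin{equation}\label{eq:s4}
 \|O\|^4\le\Tr\bigl((O^*O)^2\bigr)\le K^{C-x}(CL)^{4s}.
\end{equation}
With \eqref{eq:net}, this gives \eqref{eq:netgain} in the present case as well.

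The trace in \eqref{eq:s4} consists of four copies of the node, the second and
fourth being adjoints. A backward leg joins copies $(1,2)$ and $(3,4)$, and a
forward leg joins copies $(2,3)$ and $(4,1)$. Expand each junction as
$T[1]+2\sF/K$. A term with at least $\ell_0$ factors $T[1]$ gains
$e^{-4\beta\ell_0}\le K^{-H}$ by \eqref{eq:expr}, which suffices.

In any other term, call a leg \emph{clean} if both its junctions are
contractions. Every mixed run contains two successive clean legs of opposite
directions. Perform the contractions at the clean legs first. Each clean leg
gives $K^{-2}$. The four copies of the arc between successive clean legs of a
loop or open word form two traces if the directions agree, and one trace if
they differ. Each trace is $K$ times a loop. The arcs ending at cut slots form
boundedly many traces. Thus each change of direction within a loop or word
gains $K^{-1}$. In addition, each uncut loop with a clean leg gains $K^{-4}$
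from its original normalization. This covers the changes of direction that
occur when the list passes to a new uncut loop. The total factor is at most
$K^{C-x}$. The remaining contractions give factors at most one, and
\eqref{eq:expr} proves \eqref{eq:s4}.

\step{4. Choice of the block length}
Choose $H\ge404(C+1)$ in \eqref{eq:netgain}, so that the power of $K$ is at
most $K^{C-m}$. Since $m\ge2r/\ell-1$ and $\ell\le200H^3\beta^{-1}\log K$, this
proves \eqref{eq:netgoal}.
\end{proof}

\subsection{Persistence of good states}

We begin with a Gaussian estimate in a fixed state. Let
$Z_\omega=k^{-1/2}\sum_a\omega(a)g_aX_a$, where the $g_a$ are independent
standard Gaussians. We allow an expression to have further letters at which
matrices $Z_\omega$ are inserted. Call a loop \emph{Gaussian} if it has $j\ge1$
letters, all of this kind, its slots are pure of one kind, and its degree is at
least $j+1$.

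\begin{lemma}[Gaussian letters]\label{lem:wick}
Let the state be $(\beta,L)$-good, with $\log n\le\beta\le b$. Let such an
expression $\cE$ have $r$ chords, and $r'$ loops that are Gaussian or of form
\textup{(1)}. If $p$ is even and $p|\cE|\le e^{\beta/2}$, then
\[
 \bigl(\E_g|\cE(u)|^p\bigr)^{1/p}\le e^{-\beta(4r+r')}(CL)^{|\cE|}.
\]
\end{lemma}

\begin{proof}
Since $|\cE(u)|^p$ is of the same form, it suffices to bound $|\E_g\cE(u)|$
when $|\cE|\le e^{\beta/2}$. Apply Wick's formula and \eqref{eq:cov}. Consider a
term in which $i$ pairs become chords and the contractions of the other pairs
produce $i'$ merges. At most $2i$ Gaussian loops meet a new chord. At most
$2i'$ belong to a connected component of the contractions that contains a
merge. Any other Gaussian loop, with $j$ letters, is split into $j/2+1$ pure
empty loops. One of these has degree at least two, and so has form (1). By
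\eqref{eq:expr} and $K\ge e^{2\beta}$, the term is at most
\[
 e^{-2\beta i}K^{-i'}e^{-\beta(4r+r')}(CL)^{|\cE|}.
\]
There are at most $|\cE|^{2i}\le e^{\beta i}$ choices of the new chords. To sum
over the contractions, let $\Gamma_1$ be a normalized GUE matrix of dimension
$K_1=\lfloor\sqrt K\rfloor\ge|\cE|$. The sum of $K_1^{-2i'}$ over the pairings
is the expectation of a product of normalized traces of powers of $\Gamma_1$.
It is at most $\E(1+\|\Gamma_1\|)^{|\cE|}\le C^{|\cE|}$. Since
$K^{-i'}\le K_1^{-2i'}$, summation over $i$ finishes the proof.
\end{proof}

\begin{proposition}[Persistence]\label{prop:delay}
For every $i\in\{-4,\ldots,2\}$ and $L\ge L_1$, there is $\kappa>0$ with the
following property. Let $\kappa^{-2}\log n\le\beta\le b$ and $u\in[u_0,u_*]$.
Outside an event of probability $\exp(-e^{\kappa\beta})$, if the state at time
$u$ is $(\beta,L)$-good, then it is $(\kappa\beta,1/\kappa)$-good throughout
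$[u,u+\kappa\beta^i]$.
\end{proposition}

\begin{proof}
\step{1. The case $i=-4$}
The interval contains at most one integer. By \eqref{eq:jumpgood}, it suffices
to treat an interval without a jump and to apply the result twice. Condition on
a good state at time $u$. We have $\av Q\ge1/2$ and
$k^{-1}\sum_a\av{QX_a}^2\le1$, and hence $k^{-1}\sum_ac_a^2\le C$.

Fix $v\le u+\beta^{-4}$ and put $\Delta=1-e^{u-v}$. The increments of the
angles are $\delta_a=\sqrt{2\eta\Delta/k}\,g_a$. For complex $\zeta$, add
$\zeta\delta_a$ to $\theta_a$, and add
$\zeta(\sum_ac_a\delta_a\mp\ri\eta\Delta)$ to the spectral parameters of $R_y$
and $R_y^*$, respectively. Write $P_a=U_a^{-1}PU_a$, and keep the normalizing
factors $\eta$ and $K$ fixed. This defines a meromorphic function $D_\zeta$. Its
value at $\zeta=1$ is $D(v)$, up to a factor $e^{O(|D|)}$.

Let $|D|\le n^4$, let $p\asymp e^{\beta/10}$ be even, and put $J=n^5p$. By
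\eqref{eq:rules} and \eqref{eq:fourier}, each derivative in $\zeta$ adds one
factor and at most one letter $Z_\omega$. On an expression of size $s$, its
coefficients have absolute sum at most $Cs\sqrt\Delta\log k$. The chords are
retained, and a loop of form (1) remains of that form or becomes Gaussian. By
Lemma~\ref{lem:wick}, the $j$th Taylor coefficient of $D_\zeta$, for $j\le J$,
has $L^p$ norm at most
\[
 e^{-\beta w}(CL)^{|D|+2j}(C\sqrt\Delta\log k)^j\,
 \frac1{j!}\prod_{l<j}(|D|+2l)
 \le e^{-\beta w}(CL)^{|D|}4^{-j}.
\]
We used $\log k\le\beta^{3/2}$, which holds for large $n$. The same argument,
applied to squared Hilbert--Schmidt norms, bounds the Taylor coefficients of
each resolvent by $N^C4^{-j}$ in $L^p$. By Markov's inequality, all these bounds
hold up to a factor $3$ outside an event of probability $e^{-p/2}$.

It remains to control the Taylor remainder. For $|\zeta|\le5$ we have
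$\E e^{2\delta_a(\Im\zeta)P}\le e^{C\eta/k}$. By independence, the continued
matrices $U_a^{\pm1}$ and $U^{\pm1}$ have mean squared Hilbert--Schmidt norm at
most $CN$. The scalars $\exp(\pm\ri\zeta\sum c_a\delta_a)$ have bounded second
moment. By Cauchy's formula and Markov's inequality, all of them are at most
$e^p$ on $|\zeta|\le4$, outside probability $e^{-p}$. Now multiply
$1-e^{\ri z}U$ by the Taylor polynomial of degree $J$ of its inverse. On
$|\zeta|\le2$ the product is $I+O(e^{Cp}2^{-J})$. So the resolvents have no
poles in this disk and are bounded there by $N^C$. It follows that
$|D_\zeta|\le e^{Cpn^4}$ in the disk, and the remainder at $\zeta=1$ is at most
$e^{Cpn^4}2^{-J}$. Consequently $|D(v)|\le e^{-\beta w}(CL)^{|D|}$.

We take a union bound over a grid of times with mesh $e^{-n^7}$. The diagrams
in question are $e^{Cn^5}$-Lipschitz in the angles and the time. The Brownian
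modulus of continuity extends the bound to all times, outside probability
$\exp(-e^n)$. Lemma~\ref{lem:network} completes this case.

\step{2. From $i-1$ to $i$}
Let $\cA$ be the event that the state at time $u$ is $(\beta,L)$-good. Let
$\kappa_1$ be the constant for $i-1$ and $eC_0L$. Put
\[
 \beta_1=c_0\beta/4,\qquad \beta'=\kappa_1\beta_1,\qquad L'=1/\kappa_1,\qquad
 v_l=u+\tfrac12l\kappa_1\beta_1^{i-1}.
\]
Let $\sigma$ be the first time after $u$ at which $(\beta',L')$-goodness fails,
and put $\pi_l=\PP(\cA,\sigma\le v_l)$. The induction hypothesis gives
$\pi_1\le\exp(-e^{\beta'})$. Suppose that $\pi_l\le e^{-J}$, where
$n^7\le J\le e^{c\beta'}$.

For $1\le|D|\le n^4$, put $x=\beta w(D)/4+|D|$ and $C'=1+\log L'$. Choose an
even $p$ with $J/(4C')\le px\le J/(2C')$. Lemma~\ref{lem:moments}, applied to
the diagram $(D\overline D)^{p/2}$, gives
\[
 \PP\bigl(\cA,\ \sigma>v_l,\ |D(v_l)|>e^{-\beta w(D)/4}(eL)^{|D|}\bigr)
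 \le e^{-px}+e^{C'px}\pi_l\le2e^{-J/(4C')}.
\]
If $\cA$ holds, $\sigma>v_l$, and none of these events occurs, the state at
$v_l$ is $(\beta_1,eC_0L)$-good by Lemma~\ref{lem:network}. The induction
hypothesis at time $v_l$ now yields
\[
 \pi_{l+1}\le\pi_l+2e^{n^5-J/(4C')}+\exp(-e^{\beta'})\le e^{-J/(8C')}.
\]
Start with $J=e^{c\beta'}$. After $\lfloor c\beta'/(2\log(8C'))\rfloor$ steps we
still have $J\ge e^{c\beta'/2}$. These steps cover a time of order $\beta^i$,
which proves the claim for a sufficiently small $\kappa$.
\end{proof}

\subsection{The initial state}

\begin{lemma}[Initial estimate]\label{lem:initial}
There is an absolute constant $L_2\ge2C_0L_1$ such that the event $\cA_0$ that
the state at time $u_0$ is $(b_0,L_2)$-good has probability at least
$1-e^{-n^{10}}$.
\end{lemma}

\begin{proof}
Here $\eta=e^{-u_0}$, $\xi=E$ and $c_a=0$. We show that
\begin{equation}\label{eq:init}
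 |\E D(u_0)|\le\eta^{w(D)}C^{|D|}\qquad(|D|\le n^{15}).
\end{equation}
Markov's inequality with exponent $2n^{10}$, a union bound over diagrams of size
at most $n^4$, and Lemma~\ref{lem:network} then prove the lemma. Condition on
$V_a$ for $a>k+1$.

\step{1. Haar factors}
Suppose first that $V_1,\ldots,V_{k+1}$ are Haar distributed. Then
$U_1,\ldots,U_k,U$ are independent Haar matrices. The tensor
$\Sigma=\E[P_a\otimes P_a]$ equals $(N\sF-I\otimes I)/(N^2-1)$, so
\[
 \tfrac\eta2T_a=(P_a\otimes P_a-\Sigma)+N^{-2}(\Sigma-I\otimes I).
\]
Let $D$ have $r$ chords, and expand each in this way. Given $U$, a term has mean
zero if some index $a$ occurs in exactly one factor $P_a\otimes P_a-\Sigma$.
The proportion of $i$-tuples of indices in which no value occurs exactly once
is at most $(i/\sqrt k)^i$. A loop of degree $l$ with unitary matrices at its
letters is at most $C^l/\eta$. Hence the product of the loops with letters has
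conditional mean at most
\[
 C^{|D|}\eta^{-3r}\bigl(r/\sqrt k+N^{-2}\bigr)^r\le C^{|D|}\eta^{4r}.
\]

A pure slot of degree $l$ is a power series in $U$ or in $U^*$. Its constant
term is $(\pm\ri\eta/2)^l$, and its $j$th coefficient is at most
$C^le^{-\eta j/2}$ by Cauchy's estimate. The function $\tau(U^j)$ has mean zero
and is $jN^{-1/2}$-Lipschitz for $\|\cdot\|_{\HS}$. By concentration on
$\mathrm U(N)$~\cite{MM}, we have $|\tau(U^j)|\le jN^{-1/2}$ for all $j\ge1$,
outside probability $e^{-cN}$. On this event each loop of form (1) is at most
$C^l\eta$. This proves \eqref{eq:init} for Haar factors.

\step{2. Approximate designs}
Truncate each of these power series at degree $n^{20}/\eta$. The resulting
error in $D(u_0)$ is at most $e^{-n^{19}}$, uniformly. The truncated diagram is
a polynomial of degree at most $\eta^{-2}$ in each pair $(V_a,\overline V_a)$,
and its coefficients have absolute sum at most $N^{Ck/\eta^2}$. By independence
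and hypothesis (a), its mean differs from the Haar value by at most
$(k+1)e^{-M}N^{Ck/\eta^2}\le e^{-n^{19}}$. Both errors are smaller than
$\eta^{w(D)}$.
\end{proof}

\subsection{Propagation through all scales}

Apply Proposition~\ref{prop:delay} with $i=2$, $L=L_2$ and $\beta=c_0b$. With
the resulting $\kappa$, put
\[
 b'=\kappa c_0b,\qquad L'=1/\kappa.
\]
Let $\sigma'$ be the first time at which $(b',L')$-goodness fails, with
$\inf\emptyset=\infty$.

Short loops need not decay under the flow, so we estimate them separately. An
\emph{open diagram} $O$ is a diagram in which some letters, say $j$ of them,
are not matched. Each is filled with $\omega(a)X_a$, with its own character and
its own free index $a$. We set $\|O\|^2=k^{-j}\sum|O(a_1,\ldots,a_j)|^2$. The
weight and the potential are defined as before, and $j=0$ is allowed.

\begin{lemma}[Short loops]\label{lem:short}
Outside an event of probability $e^{-n^{31}}$, the following holds on $\cA_0$.
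Every open diagram consisting of one short loop has norm at most $e^{-100b}$ at
all times before $\sigma'$.
\end{lemma}

\begin{proof}
Expand $\|O\|^2$ by \eqref{eq:cov}. One term is a diagram of weight $2w(O)$,
and every other term contains a merge. In a $(\beta,L)$-good state, an open
diagram of bounded size therefore satisfies
\begin{equation}\label{eq:open}
 \|O\|\le C\bigl(e^{-\beta w(O)}+K^{-1}\bigr).
\end{equation}

Lemma~\ref{lem:moves} and its proof apply to open diagrams. The martingale part
of $O$ is $k^{-1/2}\sum_e\int\nabla_eO\dd\mathsf B_e$. With $e$ as a free
index, $\nabla_eO$ is a combination of open diagrams of larger weight. Define
the \emph{children} of $O$ to be these diagrams, together with those arising
from moves without small factors in the drift or in a jump. Each child has
larger weight, or the same weight and smaller $\phi$. Start from a short loop,
and stop when the weight reaches $200b/b'$. We obtain a tree whose depth and
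whose diagram sizes are bounded independently of $C_*$. By \eqref{eq:open}, its
leaves have norm at most $Ce^{-200b}$ before $\sigma'$. The same bound holds
for all its members at time $u_0$, and for each diagram multiplied by a small
factor.

Suppose that all children of $O$ have norm at most $x\ge e^{-200b}$ before
$\sigma'$. The martingale part of $O$ then has quadratic variation at most
$n^3x^2$. For a continuous martingale in a Euclidean space, the probability of
reaching norm $t$ with quadratic variation at most $v$ is at most
$Ce^{-ct^2/v}$, in any dimension~\cite{KS}. So the martingale stays below
$n^{22}x$ outside probability $e^{-n^{40}}$. If $O$ has no $Q$-loop, then
$\alpha(O)\le0$. If it has one, then after each jump $O$ is a combination of
children and terms with small factors, and it grows by a bounded factor before
the next jump. In both cases, variation of constants gives $\|O\|\le n^{25}x$.

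Induction over the tree, with a union bound over its $(nk)^C$ members, bounds
the root by $n^Ce^{-200b}$. This is at most $e^{-100b}$ if $C_*$ is large.
\end{proof}

Let $\sigma$ be the minimum of $\sigma'$ and the first time at which a short
loop has norm greater than $e^{-50b}$.

\begin{proposition}[Goodness at every scale]\label{prop:all}
We have $\PP(\cA_0,\ \sigma=\infty)\ge1-e^{-n^9}$.
\end{proposition}

\begin{proof}
Put $u_l=u_0+100bl$. For $l\ge1$, let $\cA_l$ be the event that $\cA_0$ holds,
$\sigma>u_l$, and the state at $u_l$ is $(c_0b,L_2)$-good. For large $n$ we
have $\kappa(c_0b)^2>100b$. Proposition~\ref{prop:delay} and
Lemma~\ref{lem:short} give
\begin{equation}\label{eq:survive}
 \PP(\cA_l,\ \sigma\le u_{l+1})\le e^{-n^{30}}\qquad(l\ge0).
\end{equation}
If $u_{l+1}\le u_*$, we claim that
\begin{equation}\label{eq:regain}
 \bigl|\E[D(u_{l+1});\,\cA_l,\ \sigma>u_{l+1}]\bigr|\le e^{-bw}L_1^{|D|}
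 \qquad(1\le|D|\le n^{15}),
\end{equation}
where $w=w(D)$. Use the backward expansion from $u_{l+1}$ to $u_l$, and also
halt a history as soon as $h(D')\le w/4$. For large $C_*$ we have
$(n|D|)^C\le e^{b'/8}$ in \eqref{eq:mass}. As in Lemma~\ref{lem:moments}, the
histories halted by $j\ge n|D|$ contribute at most $e^{-2bw}$. So do the
boundary terms, by \eqref{eq:survive}.

Consider a history halted by $h(D')\le w/4$. The loops that are not short carry
weight at most $w/2$. The short loops and small factors therefore carry weight
at least $w/2+j$. Bound $D'$ by a product of Hilbert--Schmidt norms, as in
\eqref{eq:net}, with each short loop as a node and all other loops as one node.
No slot is cut. By \eqref{eq:legs}, a short loop has norm at most
$e^{-50b}+C/K$, and its weight is at most four. The other node has norm at most
$C^w$ by \eqref{eq:expr}. Thus $D'$ times the small factors is at most
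$e^{-12b(w/2+j)}C^w$. By \eqref{eq:mass}, these histories contribute at most
$e^{-2bw}L_1^{|D|}$.

Finally, consider a history that reaches $u_l$. Let $h_0>w/4$ be the minimum of
$h$ along it. The exponential in \eqref{eq:coef} is at most $e^{-100bh_0/12}$.
At the time of the minimum, the short loops have total size at most $C(w+j)$.
Hence $|D'|\le h_0+C(w+j)$. By $(b',L')$-goodness and \eqref{eq:mass}, these
histories contribute at most
\[
 L_1^{|D|}\sum_je^{-b'(w+j)/2}\max_{h_0>w/4}\bigl(L'e^{-100b/12}\bigr)^{h_0}
 \le e^{-2bw}L_1^{|D|}.
\]
This proves \eqref{eq:regain}.

Now apply Markov's inequality with exponent $2n^{10}$. On $\cA_l$, outside
probability $e^{-n^{10}}$, we have $\sigma>u_{l+1}$, and all diagrams of size at
most $n^4$ satisfy \eqref{eq:good} at time $u_{l+1}$ with parameters
$(b,2L_1)$. Lemma~\ref{lem:network} gives
$\PP(\cA_l\setminus\cA_{l+1})\le e^{-n^{10}}$. There are at most $n$ steps, and
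\eqref{eq:survive} covers the last incomplete one. Together with
Lemma~\ref{lem:initial}, this proves the proposition.
\end{proof}

\subsection{Proof of microscopic isotropy}\label{sec:proofinput}

\begin{proof}[Proof of Theorem~\ref{th:input}]
We prove the theorem for the state at time $u_*$, with $\eta=e^{-u_*}$. Its
matrices have the required law.

\step{1. Recovering the initial accuracy}
Define tensors $\widetilde T_a$ as follows. They equal $T_a$ at time $u_0$.
Between jumps, $\eta(U_a\otimes U_a)\widetilde T_a(U_a\otimes U_a)^*$ is
constant. At a jump, $\widetilde T_a$ is replaced by
$(\pi\otimes\pi)\widetilde T_a$. Thus they obey the rules \eqref{eq:rules} for
$T_a$, but lack the second term of \eqref{eq:jump}. In particular,
\begin{equation}\label{eq:shift}
 \widetilde T_a-T_a\ \text{ has the form }\ I\otimes Y+Y\otimes I.
\end{equation}
Up to time $\sigma$ we have $\av Q\le2$ at every jump. So each jump increases
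$\|\widetilde T_a\|$ by a factor at most $9$, and $\|\widetilde T_a\|\le N^C$.

Call a chord \emph{marked} if it is evaluated with $\widetilde T_a$.
Lemma~\ref{lem:moves} holds with marked chords, and no move deletes one. Let
$D$ have two marked chords and size at most $100$. Put $p=2n^5$, and expand
$(D\overline D)^{p/2}$ backward from $u_*$ to $u_0$ on $\cA_0$. Each resulting
$D'$ has $2p$ marked chords, which are ordinary chords at time $u_0$. The
histories that reach $u_0$ therefore contribute at most $(n^Ce^{-8b_0})^p$.

For the other terms, expand the marked tensors in the basis
$E_i\otimes E_{i'}$ and use Cauchy--Schwarz. The resulting sum of squares is
obtained from $D'\overline{D'}$ by contracting each marked letter with its
mirror image. By \eqref{eq:expr}, up to time $\sigma$ the value of $D'$ is at
most
\[
 N^{Cp}e^{-b'(w(D')-8p)/2}(CL')^{|D'|}.
\]
Halted histories have $j\ge n^6$, and boundary terms carry the probability
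$e^{-n^9}$ from Proposition~\ref{prop:all}. Both contributions are at most
$e^{-n^6}$. By Markov's inequality, outside probability $e^{-n^5}$ we have
$\sigma=\infty$ and
\begin{equation}\label{eq:marked}
 |D(u_*)|\le e^{-7b_0}\quad\text{for all such }D.
\end{equation}

\step{2. Placing the window}
The angles do not depend on the initial energy $E$. Their increments over time
intervals of length at most one are at most one, outside probability
$e^{-n^5}$. The jump rule gives $|c_a|\le(2N)^n$, and $Q$ is $N^C$-Lipschitz in
$\xi$. Induction over the at most $n$ jumps shows that $E\mapsto\xi(u_*)$ is
$e^{Cn^3}$-Lipschitz. This map commutes with translation by $2\pi$, so it is
onto. Take a union bound over initial energies in a grid of mesh $e^{-n^4}$ on
the circle. With probability at least $1-e^{-n^2}$, every real number is then
within $N^{-3}$ of a final center $\xi(u_*)$ for which $\sigma=\infty$ and
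\eqref{eq:marked} holds. Since $\av{R_0}-\ri=2m(\xi+\ri\eta)-\ri$ is a short
loop, part (i) follows. For part (ii), choose such a center with
$|\xi|\le N^{-3}$.

\step{3. Microscopic resolvents}
Put $S(z)=\eta(G(z)+\ri/2)$ and $S=S(\xi+\ri\eta)=R_0+R_\infty$. By
\eqref{eq:ward}, $\|S\|_{\HS}^2\le CK$. For $z$ as in part (ii),
\[
 S(z)^{-1}=\rho S^{-1}+\rho',\qquad \rho=e^{\ri(z-\xi-\ri\eta)},\qquad
 \rho'=\frac{1-\rho}{\ri\eta}=O(1).
\]
Thus $S(z)=\rho^{-1}S(1-\rho'S(z))$. Since $\|S(z)\|\le K^2$, it follows that
$\|S(z)\|_{\HS}\le K^3$. Write $\widehat F_i=\eta F_i$ and iterate the identity
once. Each $\widehat F_i$ is then a bounded combination of slots of degree one
or two, plus a matrix $SBS$ with $\|B\|_{\HS}\le K^C$. Each product
$\widehat F_i\widehat F_j$ has the same form, with slots of degree between two
and four. By \eqref{eq:ward}, so does $\eta Q_\circ$.

Centering annihilates the identity. By \eqref{eq:shift}, the difference in part
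(ii) is therefore obtained by inserting $\frac\eta{2k}\sum_a\widetilde T_a$
into $(Y,Y')\mapsto\cB(\mathring Y,\mathring Y')$. Expanding the centering, we
get a combination, with coefficients at most $K^C$, of the quantities
\[
 \av{\widehat F_1\bullet\widehat F_2\bullet},\qquad
 \av{\widehat F_1\widehat F_2\bullet}\av{\widehat F_3\widehat F_4\bullet},
\]
each with one marked chord. Here the $F_i$ range over the set in part (ii).
Substitute the decompositions above and apply Cauchy--Schwarz in the entries of
the matrices $B$. The squared modulus of each term is at most $K^C$ times an
expression of size at most $100$ with two marked chords. By
Lemma~\ref{lem:reduce} and \eqref{eq:marked}, the difference is at most
$K^Ce^{-3b_0}$, with $C$ absolute. Since $K=e^{200b}$ and $b_0=C_1b$, this is
at most $1/n$ once $C_1$ is a sufficiently large absolute constant.
\end{proof}

\section{Loop equations and the point-process limit}\label{sec:loop}

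By hypothesis (b), the law of $\Xi_E$ does not depend on $E$. Put
\[
 x_j=N\lambda_j/2,\qquad
 s_N(w)=2m(2w/N)=\frac1N\sum_{j=1}^N\cot\frac{x_j-w}N,\qquad
 \Lambda=1+|s_N(\ri)|.
\]
Then $s_N$ is a Nevanlinna function with representing measure $\Xi_0$. On
compact subsets of $\mathbb C\setminus\R$, it and its derivatives are
$O(\Lambda)$. For $w_1,\ldots,w_p\in\mathbb C\setminus\R$ define
\[
 \mathcal L(s)=\bigl(s(w_1)^2+1\bigr)\prod_{j=2}^ps(w_j)
 +\sum_{j=2}^p\partial_{w_j}\frac{s(w_1)-s(w_j)}{w_1-w_j}
 \prod_{\substack{2\le l\le p\\l\ne j}}s(w_l),
\]
with holomorphic continuation at coinciding arguments. We use
\cite[Theorem~1.5]{BH} with $\beta=2$. It concerns a random Nevanlinna function
$s$ whose representing measure is a locally finite counting measure and whose
values have all moments. If $\E\mathcal L(s)=0$ for all $p\ge1$ and all
$w_1,\ldots,w_p$, then this measure has the law of $\Theta_2$.

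\begin{proposition}[Approximate loop equations]\label{prop:loop}
For fixed $p$ and $w_1,\ldots,w_p$, we have
$|\E\mathcal L(s_N)|\le Cn^{-1/2}\,\E\Lambda^p$.
\end{proposition}

\begin{proof}
\step{1. Integration by parts}
Take $k$ and $\eta$ from Theorem~\ref{th:input}, and put $K=N\eta/2$ and
$z_j=2w_j/N$. Set
\[
 \Phi=G(z_1)-G(\ri\eta),\qquad F=\prod_{j=2}^ps_N(w_j),\qquad
 f_a=\tau(\Phi\mathring P_a)F,\qquad
 \gamma_a=\frac{\tau(Q_\circ P_a)}{\tau(Q_\circ)}.
\]
Hypothesis (b) gives $\E\partial_{P_a}f_a=0$ and
$\E\partial_I(\gamma_af_a)=0$, where $P_a$ is held fixed in both derivatives.
Subtract these identities, and use
$\partial_Y\gamma_a=\tau((\partial_YQ_\circ)\mathring P_a)/\tau(Q_\circ)$. We
obtain $\E\cB_*(\mathring P_a,\mathring P_a)=0$, where
\begin{align*}
 \cB_*(Y,Y')={}&\tau\bigl((\partial_Y\Phi)Y'\bigr)F+\tau(\Phi Y')\,\partial_YF\\
 &-\frac{F\tau(\Phi)}{\tau(Q_\circ)}\tau\bigl((\partial_YQ_\circ)Y'\bigr)
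 -\frac F{\tau(Q_\circ)}\tau(\Phi Y)\,\tau\bigl((\partial_IQ_\circ)Y'\bigr).
\end{align*}
All these quantities are deterministically bounded by a power of $N$. We may
therefore restrict to the event of Theorem~\ref{th:input}. By \eqref{eq:res},
$\Phi$ is $G(z_1)G(\ri\eta)+\frac14$ times a scalar of order $\eta$. By
\eqref{eq:der}, $\cB_*$ is then a combination of the forms in
Theorem~\ref{th:input}(ii), with coefficients $O(\Lambda^p)$. Averaging over
$a$, we may replace $\mathring P_a$ by $\mathring\Gamma$ with an error
$O(\Lambda^p/n)$.

\step{2. Removing the centering}
With $\widehat Q=Q_\circ/\tau(Q_\circ)$ we have $\|\widehat Q\|\le C/\eta$ and
\[
 \E_\Gamma[\mathring\Gamma\otimes\mathring\Gamma]=\sF/N
 +N^{-2}\bigl(\tau(\widehat Q^2)I\otimes I-\widehat Q\otimes I-I\otimes\widehat Q\bigr).
\]
By \eqref{eq:ward} and Cauchy--Schwarz,
\[
 \tau(|G(z_j)|^2)\le CN\Lambda,\qquad \tau(|G(\ri\eta)|^2)\le C/\eta,\qquad
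 \tau(|\Phi|)\le C\sqrt{K\Lambda}.
\]
Hence $|\cB_*(Y,Y')|\le CN\sqrt K\Lambda^p\|Y\|\|Y'\|$. Replacing
$\mathring\Gamma$ by $\Gamma$ therefore costs $O(K^{-1/2}\Lambda^p)$.

\step{3. The Gaussian average}
Write $m_1=m(z_1)$ and $m_0=m(\ri\eta)=\ri/2+O(1/n)$. By \eqref{eq:der},
$\E_\Gamma\tau((\partial_\Gamma G(z))\Gamma)=-m(z)^2-\frac14$. The first and
third terms of $\E_\Gamma\cB_*(\Gamma,\Gamma)$ thus sum to
\[
 -(m_1-m_0)(m_1-\overline m_0)F=-\tfrac14\bigl(s_N(w_1)^2+1\bigr)F+O(\Lambda^p/n).
\]
For the other two we use
$\E_\Gamma[\tau(Y\Gamma)\tau(Y'\Gamma)]=N^{-2}\tau(YY')$. The fourth term is
$O(K^{-3/2}\Lambda^p)$, since $\|\partial_IQ_\circ\|\le C\eta^{-2}$. In the
second term, $\partial_Ys_N(w_j)=-2\tau(G'(z_j)Y)$. Differentiating
\eqref{eq:res} gives
\[
 -2N^{-2}\tau\bigl(\Phi G'(z_j)\bigr)
 =-\frac14\,\partial_{w_j}\frac{s_N(w_1)-s_N(w_j)}{w_1-w_j}+O(\Lambda/K),
\]
where the error includes the contribution of $G(\ri\eta)$. Altogether,
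$\E_\Gamma\cB_*(\Gamma,\Gamma)=-\frac14\mathcal L(s_N)+O(\Lambda^p/n)$.
\end{proof}

\begin{proof}[Proof of point-process convergence in Theorem~\ref{th:design} and
the main theorem]
For $r\ge2$, apply Proposition~\ref{prop:loop} with $w_1=\ri$ and
$F=s_N(\ri)^{r-2}s_N(-\ri)^r$. It gives
$\E|s_N(\ri)|^{2r}\le C_r\E\Lambda^{2r-1}$. Hence every moment of $\Lambda$ is
bounded uniformly in $n$. Since $\Xi_0([-t,t])\le(1+t^2)\Im s_N(\ri)$, we also
have
\begin{equation}\label{eq:counts}
 \sup_n\E\,\Xi_0([-t,t])^r<\infty\qquad(t>0,\ r\ge1).
\end{equation}
The pairs $(s_N,\Xi_0)$ are therefore tight, for locally uniform and vague
convergence. In a subsequential limit $(s,\Xi)$, the function $s$ is Nevanlinna
and its representing measure is the counting measure $\Xi$. The moment bounds
and Proposition~\ref{prop:loop} show that $s$ has all moments and that
$\E\mathcal L(s)=0$. By the cited theorem, $\Xi$ has the law of $\Theta_2$.
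This identifies every subsequential limit.
\end{proof}

\appendix
\section{Correlations, gaps and the form factor}\label{app:gaps}

We prove the conclusions of Theorem~\ref{th:gaps} under the hypotheses of
Theorem~\ref{th:design}. Part (i) follows from convergence in distribution and
the uniform integrability given by \eqref{eq:counts}.

For the other parts, consider the random probability measure
$\nu_n=\frac1{2\pi}\int_0^{2\pi}\delta_{\Xi_E}\dd E$ on configurations. It is
translation invariant, and its mean converges to the law of $\Theta_2$. Hence
$(\nu_n)$ is tight. Each subsequential limit is a random translation-invariant
law whose mean is the law of $\Theta_2$. That law is ergodic~\cite{Sos}, and so
is extremal among invariant laws. Therefore $\nu_n$ converges to it in
probability.

Fix a nonnegative $\chi\in C_c(\R)$ with integral one. For $f\in C_c(\R^r)$,
put
\[
 \Psi(\Xi)=\pi\sum_j\chi(x_j)f(x_{j+1}-x_j,\ldots,x_{j+r}-x_{j+r-1}),
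\]
where $(x_j)$ is the increasing enumeration of $\Xi$. The average in part (ii)
is exactly $\int\Psi\dd\nu_n$. The functional $\Psi$ depends on a bounded
interval, is continuous at almost every realization of $\Theta_2$, and is
bounded by a multiple of a local count. By \eqref{eq:counts}, the average
converges in $L^1$ to $\E\Psi(\Theta_2)$. This is
$\E f(\mathsf g_1,\ldots,\mathsf g_r)$ by the definition of the Palm law. The
limit is a probability measure, so the convergence extends to $f\in C_b(\R^r)$.

For part (iii), let $\widehat\varphi(x)=\int\varphi(t)e^{-\ri tx}\dd t$.
Poisson summation gives
\[
 \frac1{N^2}\sum_{t\ge1}\varphi(t/N)|\Tr U^t|^2
 =\frac1N\sum_{j=1}^N\sum_{l\in\Z}\widehat\varphi\bigl(2(x_l-x_j)\bigr).
\]
By stationarity and \eqref{eq:counts}, the product of the counts in any two
unit intervals has bounded expectation. Since $\widehat\varphi$ decays rapidly,
the terms with $|x_l-x_j|>t$ tend to zero in $L^1$ as $t\to\infty$, uniformly
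in $n$. After a continuous truncation, the argument for part (ii) applies. The
limit in $L^1$ is
\[
 \widehat\varphi(0)+\frac1\pi\int_\R\widehat\varphi(2x)
 \Bigl(1-\frac{\sin^2x}{x^2}\Bigr)\dd x
 =\int_0^\infty\varphi(t)\min(t,1)\dd t.
\]
This completes the proofs of Theorems~\ref{th:gaps} and~\ref{th:design}.\qed

\end{document}
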